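\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\LG}{{}^LG}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\triv}{\mathbf 1}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Eis}{\operatorname{Eis}}
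\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cInd}{\operatorname{c-Ind}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Monodromy of global Langlands parameters]{Socles of Induced Representations and the Monodromy of Global Langlands Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of a connected
reductive group over a global function field, and let $\sigma$ be a
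Galois parameter attached to it by V.~Lafforgue. We show that if a local
component of $\pi$ embeds in a parabolically induced representation,
then $\sigma$ factors locally through the dual parabolic subgroup, with
the prescribed Levi part. Consequently, a cuspidal representation that
is tempered at one unramified place is tempered at every place, and its
parameter satisfies local--global compatibility including the monodromy
operator. For all cuspidal representations we bound the exponents and
the monodromy at the ramified places.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that a local component of a cusp form lies in the socle of an
induced representation. One would like to know what this forces on the
monodromy of the associated Galois representation.

Bella\"iche and Chenevier needed such information to construct classes
in Selmer groups. They singled out certain regular principal series
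whose socles should force the monodromy to vanish
\cite[Section~6.6]{BC09}. Li, Yang, Zhang, and Zhao \cite{LYZZ} settled
the local half of the question for all regular principal series of
quasi-split $p$-adic groups. They computed the parameter of the socle
under Solleveld's correspondence \cite{Sol23}, and found that its
monodromy is a sum of positive root vectors. The other half of the
question is whether the Galois representation obeys the same rule.

Over a function field, V.~Lafforgue attached Galois parameters to the
cusp forms of every reductive group \cite{Laf18}. Genestier and
Lafforgue proved that the local component determines the local Galois
parameter up to semisimplification \cite{GL17}, and Li-Huerta identified
the result with the parameter of Fargues and Scholze \cite{FS,LH23}.
Semisimplification discards the monodromy. Compatibility including
monodromy is known for $\mathrm{GL}_n$ \cite{LLaf02}, and Salmon has
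bounded the monodromy at places of parahoric level \cite{Sal23}.

The same gap appears in the Ramanujan conjecture. The Galois parameter
detects temperedness at unramified places, which is the setting of
\cite{ST21,CH23,OAIa}. At a ramified place, tempered and nontempered
representations can share a semisimple parameter. Temperedness at such
places has been obtained for globally generic representations of split
classical groups \cite{Lom09} and, in the recent preprint \cite{OAIb},
of split adjoint exceptional groups.

Theorem~\ref{thm:main} answers the opening question over function
fields. It applies to every reductive group, every place, and every
parabolic subgroup, with no assumption of regularity, genericity, or
small depth. Corollary~\ref{cor:ramanujan} shows that a cuspidal
representation is never further from being tempered at a ramified place
than at an unramified one. Corollary~\ref{cor:monodromy} adds the
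monodromy operator to local--global compatibility.

The theorem is what the categorical conjectures of Hellmann and Zhu
\cite{Hel23,Zhu20} lead one to expect, but we do not use those
conjectures. The proof combines three known constructions. The first is
Li-Huerta's uniformization of global shtukas. The second is the
filtration on Hecke translates of Eisenstein series, due to Braverman
and Gaitsgory \cite{BG02} and studied on the Fargues--Fontaine curve by
Hamann \cite{Ham22}. The third is the Koszul complex of Arkhipov and
Bezrukavnikov \cite{AB09}. From the last two we derive a relation among
local excursion morphisms, and the first carries that relation to the
Galois parameter.

\subsection{Conventions and the main theorem}

Let $F$ be a global function field of characteristic $p$, with ad\`ele
ring $\A$. Choose a prime $\ell\ne p$ and an isomorphism $\Qlb\cong\C$,
by which we identify the two fields. Let $G$ be a connected reductive
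group over $F$. Put $\LG=G^\vee\rtimes\mathrm{Gal}(\widetilde F/F)$ for
a finite Galois splitting field $\widetilde F$, and write $\fg^\vee$ for
the Lie algebra of $G^\vee$.

For a cocompact lattice $\Xi$ in $Z_G(F)\backslash Z_G(\A)$, put
\[
 \cA=\bigoplus_{\alpha\in\ker^1(F,G)}
 C_c^\infty\bigl(G_\alpha(F)\backslash G(\A)/\Xi,\Qlb\bigr).
\]
The cuspidal part of $\cA$ is a direct sum of generalized eigenspaces
$\mathfrak H_\sigma$ for the excursion operators. They are indexed by
$G^\vee$-conjugacy classes of continuous semisimple parameters
$\sigma:\mathrm{Gal}(\overline F/F)\to\LG$
\cite[Theorems~11.11 and~12.3]{Laf18}. Throughout, $\pi$ is an
irreducible subrepresentation of $\mathfrak H_\sigma$. Every cuspidal
representation has a twist by a character that is of this form.

Let $v$ be a place, with Weil group $W_v$, inertia group $I_v$, and
geometric Frobenius $\Fr$, so that $\|\Fr\|=q_v^{-1}$. By Grothendieck's
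monodromy theorem, the restriction $\sigma_v$ of $\sigma$ to $W_v$ has
the form
\begin{equation}\label{eq:WD}
 \sigma_v(\Fr^n\gamma)=u^n\,\phi(\Fr^n\gamma)\exp\bigl(t_\ell(\gamma)N\bigr),
 \qquad \gamma\in I_v .
\end{equation}
Here $\phi$ is semisimple with finite image on $I_v$, the element $u$ is
unipotent and commutes with $\phi$ and $N$, and $N$ lies in
\[
 \cV_\phi=\{X\in\fg^\vee:\Ad(\phi(w))X=\|w\|X\text{ for all }w\in W_v\}.
\]
We call $(\phi,N)$ the Weil--Deligne parameter of $\sigma_v$. The
reductive group $Z_\phi=Z_{G^\vee}(\phi)$ acts on $\cV_\phi$.

For an irreducible smooth representation $\rho$ of a reductive group
over $F_v$, let $\phi_\rho$ be its semisimple parameter
\cite[Theorem~I.9.6]{FS}. Sign conventions in the literature differ by
the Chevalley involution. We choose them so that $|\cdot|$ corresponds
to $\|\cdot\|$, both locally and globally. Then \cite[Theorem~A]{LH23}
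says that
\begin{equation}\label{eq:ss}
 \phi\ \text{ is conjugate to }\ \phi_{\pi_v}.
\end{equation}

Let $P$ be a parabolic subgroup of $G_{F_v}$ with Levi factor $M$, and
let $I_P$ denote normalized induction. Let $P^\vee\supset M^\vee$ be the
dual groups, with Lie algebras $\fp^\vee\supset\fm^\vee$. The roots of
$P^\vee$ are the coroots of $P$. If $\pi_v$ is a subquotient of
$I_P(\tau)$, then $\phi_{\pi_v}$ is $\phi_\tau$ followed by
${}^LM\subset\LG$.

\begin{theorem}\label{thm:main}
Let $\tau$ be an irreducible smooth representation of $M(F_v)$, and
suppose that $\pi_v$ is a subrepresentation of $I_P(\tau)$. After
conjugation by $G^\vee$, we have
\begin{equation}\label{eq:main}
 \sigma(W_v)\subset{}^LP,\qquad \phi=\phi_\tau,\qquad N\in\fp^\vee .
\end{equation}
\end{theorem}

To state the consequences we need three exponents. Each is a real
cocharacter of a torus in $G^\vee$, which we view in $\fg^\vee$.

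The \emph{real part} $\lambda$ of $\phi$ is defined as follows. In every
representation of $\LG$, the eigenvalues of $\phi(\Fr)$ on the
$c$-eigenspace of $\lambda$ have absolute value $q_v^{-c}$.

Every representation of $\LG$, composed with $\sigma$, is a direct sum
of pure local systems of real weights \cite[Chapter~VII]{LLaf02}. This
grading respects tensor products. It therefore comes from a real
cocharacter $\nu$ centralizing $\sigma$, normalized so that its
$c$-eigenspace has weight $-2c$. Let $\nu(\sigma)$ be the dominant
conjugate of $\nu$.

For $\tau$ as above, let $e(\tau)\in X^*(M)\otimes\R$ be the real part
of its central character. By the Langlands classification, $\pi_v$ is
the socle of some $I_P(\tau)$ with $\tau$ essentially tempered and
$e(\tau)$ strictly antidominant. We call $(P,\tau)$ the \emph{Langlands
datum} of $\pi_v$, and let $\nu(\pi_v)$ be the dominant conjugate of
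$e(\tau)$. Thus $\pi_v$ is tempered exactly when $\nu(\pi_v)=0$.

Write $x\leq y$ if $y-x$ is a nonnegative combination of positive
coroots of $G^\vee$. Call $v$ \emph{unramified} if $\pi_v$ has a nonzero
vector fixed by a hyperspecial subgroup.

\begin{corollary}[Exponents at ramified places]\label{cor:ramanujan}
For every place $v$ we have $\nu(\pi_v)\leq\nu(\sigma)$, with equality
if $v$ is unramified. In particular, if $\pi$ is tempered at one
unramified place, then it is tempered at every place.
\end{corollary}

\begin{definition}[Langlands lift]\label{def:lift}
Let $(P,\tau)$ be the Langlands datum of $\pi_v$, and let $\lambda$ be
the real part of $\phi_\tau$. A \emph{Langlands lift} of $\pi_v$ is a
pair $(\phi_\tau,N_\tau)$ with $N_\tau\in\cV_{\phi_\tau}$, such that
$N_\tau$ and $2(\lambda-e(\tau))$ are the raising and neutral elements
of an $\mathfrak{sl}_2$-triple in $\fm^\vee$, possibly zero.
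\end{definition}

The condition says that $(\phi_\tau,N_\tau)$ is an essentially tempered
parameter for $M$. Consider a local Langlands correspondence that
refines $\rho\mapsto\phi_\rho$, preserves temperedness, and respects the
Langlands classification. It must assign a Langlands lift to $\pi_v$.
This applies to Solleveld's correspondence for principal series and to
the parameters of Gan, Harris, and Sawin \cite{GHS24}.

\begin{corollary}[Compatibility with monodromy]\label{cor:monodromy}
A Langlands lift $(\phi_\tau,N_\tau)$ of $\pi_v$ is unique up to
conjugacy. If $\sigma$ is conjugated so that $\phi=\phi_\tau$, then
\[
 N\in\overline{Z_\phi\cdot N_\tau}.
\]
If $\pi$ is tempered at one unramified place, then at every place $v$
the Weil--Deligne parameter of $\sigma_v$ is the Langlands lift of
$\pi_v$.
\end{corollary}

Section~\ref{sec:excursion} introduces excursion morphisms and recalls
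the comparison between local and global shtukas. In
Section~\ref{sec:induction} we compute Hecke operators on induced
representations. Section~\ref{sec:kernels} constructs the Koszul
complex, and Section~\ref{sec:eigenvectors} uses it to produce
eigenvectors for $\sigma_v$. The theorem and its corollaries are proved
in Section~\ref{sec:proof}, where we also return to the condition of
Bella\"iche and Chenevier. Section~\ref{sec:G2} treats a principal
series of $G_2$ that is not regular.

\section{Excursion morphisms and shtukas}\label{sec:excursion}

Let $\Gamma$ be $W_v$ or the global Weil group $W_F$. A \emph{system}
for $\Gamma$ assigns to each finite set $I$ a linear functor
$U\mapsto H_U$, from representations of $(\LG)^I$ to objects with an
action of $\Gamma^I$. These functors are compatible with fusion, that
is, with restriction along diagonal maps; see \cite{Laf18} and
\cite[Section~VIII.4]{FS}. The object underlying $H_U$ is a functor of
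the restriction of $U$ to the diagonal $G^\vee$. Passing to direct
summands defines $H_V$ for every representation $V$ of $G^\vee$.

\begin{definition}[Excursion morphisms]
Let $V$ and $V'$ be representations of $G^\vee$. An \emph{excursion
morphism} $a:V\to V'$ is a formal linear combination of data
$(I,U,x,\xi,(\gamma_i))$. Here $U$ is a representation of $(\LG)^I$, the
maps $x:V\to U$ and $\xi:U\to V'$ are $G^\vee$-equivariant, and
$\gamma_i\in\Gamma$. In a system, such a datum acts by
\[
 H_V\xrightarrow{\ x\ }H_U\xrightarrow{(\gamma_i)}H_U
 \xrightarrow{\ \xi\ }H_{V'} .
\]
Its \emph{value} at a parameter $\psi:\Gamma\to\LG$ is the linear map
$a(\psi)=\xi\circ(\psi(\gamma_i))\circ x$. We call $a$ \emph{local} if
$\Gamma=W_v$.
\end{definition}

For $V=V'=\triv$ these are the excursion operators. The general case is
implicit in \cite{LZ18}. Tensor products of data are formed by taking
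disjoint unions of index sets.

To compose two data with middle terms $U$ and $U'$, first enlarge $V'$
to a representation of $\LG$. Then use
$U\boxtimes V'^*\boxtimes U'$, with $1\in\Gamma$ on the new factor, and
insert the coevaluation and evaluation maps of $V'$. Elements of
$\Gamma$ on one factor commute with morphisms on the other factors. The
zigzag identity for $V'$ therefore shows that actions and values respect
composition, as in \cite[Section~10]{Laf18}.

\begin{lemma}\label{lem:values}
Let $V$ and $V'$ be representations of $G^\vee$.
\begin{enumerate}
\item Every $Z_{G^\vee}(\sigma)$-equivariant map $V\to V'$ is the value
at $\sigma$ of an excursion morphism for $W_F$.
\item For every $Z_\phi$-equivariant map $f:V\to V'$ there is a local
excursion morphism $a$ with $a(\sigma_v)=a(\phi)=f$.
\item There is a local excursion endomorphism $a$ of $V$ with
$a(\sigma_v)=N$ and $a(\phi)=0$.
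\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be $\sigma$ or $\phi$. The image of $\phi$ is finitely
generated, and $\sigma(W_F)$ is dense in a compact $\ell$-adic Lie
group. Hence there are $\gamma_1,\dots,\gamma_n\in\Gamma$ whose images
generate a Zariski dense subgroup of the image of $\psi$. The Zariski
closure is reductive, so the $G^\vee$-orbit of $(\psi(\gamma_i))$ in
$(\LG)^n$ is closed \cite[Theorem~3.6]{Ric88}. Any map $V\to V'$
commuting with the stabilizer is therefore the value at this point of a
$G^\vee$-equivariant regular function $J:(\LG)^n\to\Hom(V,V')$.

For $y\in V$, define a $V'$-valued function on $(\LG)^{n+1}$ by
\[
 x(y)(g_0,\dots,g_n)=J(g_1g_0^{-1},\dots,g_ng_0^{-1})\,g_0y
 \qquad(g_0\in G^\vee),
\]
extended by zero for $g_0\notin G^\vee$. Let $U$ be the span of the
right translates of these functions, and let $\xi$ be evaluation at the
identity. Both $x$ and $\xi$ are $G^\vee$-equivariant. With the elements
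$(1,\gamma_1,\dots,\gamma_n)$ they form a datum with the required value.
This proves (1), and gives a datum with $a(\phi)=f$ in (2).

For $w=\Fr^k$ and for $w\in I_v$, the semisimple part of $\sigma_v(w)$
is $\phi(w)$. In a given representation, one polynomial therefore takes
both $\sigma_v(w)$ and $\phi(w)$ to $\phi(w)$. Taking products, we find
for each $\gamma_i$ an element of $\Qlb[W_v]$ that acts as
$\phi(\gamma_i)$ on the $i$th factor of $U$, through $\sigma_v$ as well
as through $\phi$. Substituting these elements for the $\gamma_i$
proves (2).

For (3), make $V$ a summand of a representation of $\LG$. Choose
$\gamma\in I_v$ with $\phi(\gamma)=1$ and $t_\ell(\gamma)\ne0$, and take
a long enough truncation of $t_\ell(\gamma)^{-1}\log\gamma$.
\end{proof}

We use two systems. In the \emph{global system}, $H_U$ is the compactly
supported cohomology in degree zero of the stacks of shtukas modulo
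$\Xi$, with coefficients in the Satake sheaf of $U$, in the limit over
all levels. The action of $W_F^I$ on all of $H_U$ is due to Xue
\cite{Xue20}. It commutes with $G(\A)$, and $H_\triv=\cA$. An excursion
operator $a$ has the single eigenvalue $a(\sigma)$ on
$\mathfrak H_\sigma$.

For the \emph{local system}, let $E$ be a sufficiently large finite
extension of $\Q_\ell(\sqrt p)$, with ring of integers $\Lambda$. Let
$\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve of
$F_v$, and let $i_1:[*/G(F_v)]\to\Bun_G$ be the open stratum of the
trivial bundle. The Hecke stack $\Hck_G^I$ classifies modifications
$\cE_1\dashrightarrow\cE_2$ at $I$ points. Let $h_1$ remember $\cE_1$,
and let $h_2$ remember $\cE_2$ and the points.

The Hecke functors $T_U$ on $D_{\mathrm{lis}}(\Bun_G,\Lambda)$ form a
monoidal system for $W_v$ and preserve compact objects
\cite[Section~IX.2]{FS}. They commute with reduction modulo $\ell^m$.
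With torsion coefficients they are given by
\[
 T_U(\cK)=h_{2!}(h_1^*\cK\otimes\cS_U).
\]
We label the kernels so that $\cS_U$ is the Satake sheaf of $U$ on the
fibres of $h_1$. Excursion operators then act on an irreducible
representation $\rho$ through $\phi_{\rho^\vee}$; this sign is checked
in Remark~\ref{rem:sign}.

For a finitely generated projective smooth $\Lambda[G(F_v)]$-module $Q$,
put
\[
 \mathsf T_U(Q)=H^0(i_1^*T_Ui_{1!}Q),\qquad
 H_U(Q)=(H_U\otimes_\Lambda Q)_{G(F_v)} .
\]

\begin{theorem}[Li-Huerta]\label{thm:uniformization}
There is a family of maps $\Theta:\mathsf T_U(Q)\to H_U(Q)$, each of
which commutes with local excursion morphisms and with the endomorphisms
of $Q$. For $U=\triv$, their images span $H_\triv(Q)$.
\end{theorem}

\begin{proof}
We recall what is constructed in \cite[Sections~5--6]{LH23}, and then
check the compatibility with endomorphisms of $Q$.

Let $K\subset G(F_v)$ be a pro-$p$ principal congruence subgroup, and
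first take $Q=\cInd_K^{G(F_v)}\Lambda$. Then $H_U(Q)=H_U^K$. The group
$\mathsf T_U(Q)$ is the compactly supported cohomology of the space of
local shtukas with level $K$ and with a framing by the trivial isocrystal
\cite[Section~IX.3]{FS}.

Fix a global shtuka without legs, with a level structure away from $v$.
Gluing a local shtuka to it by means of the framing defines Li-Huerta's
uniformization morphism. This morphism is \'etale and respects the
Satake sheaves. He shows that the induced map $\Theta$ on compactly
supported cohomology is compatible with morphisms of representations,
with fusion, and with the action of $W_v^I$. This is the statement from
which he deduces \eqref{eq:ss}.

When there are no legs, $\Theta$ is pushforward along
\[
 G(F_v)/K\longrightarrow G_\alpha(F)\backslash G(\A)/KK^v\Xi,
 \qquad g\longmapsto gg^v .
\]
Translating by $G(\A^v)$ and twisting by $\alpha\in\ker^1(F,G)$ gives
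every base point $(\alpha,g^v)$. As the base point and the level $K^v$
vary, the images span $\cA^K$.

The endomorphisms of $Q$ are the Hecke operators at $v$. By fusion it is
enough to compare them when there is one leg. At infinite level, an
element of $G(F_v)$ acts on local and on global shtukas in the same way.
It reglues the bundle along $v$ by means of the level structure. This
leaves the shtuka unchanged away from $v$ and transports the framing, so
it commutes with the gluing above. Level structures at $v$ on a local
shtuka and on its image are the same, so the squares for a change of
level are cartesian. Thus $\Theta$ commutes with Hecke operators at $v$.

Finally, any $Q$ is a direct summand of a finite sum of copies of
$\cInd_K^{G(F_v)}\Lambda$ for small $K$, and the general case follows.
\end{proof}

\section{Hecke operators and parabolic induction}\label{sec:induction}

In this section the coefficient ring is $\Lambda/\ell^m$, and
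representations of dual groups are lattices. Consider the maps
\[
 \Bun_G\xleftarrow{\ \mathsf p\ }\Bun_P\xrightarrow{\ \mathsf q\ }\Bun_M
\]
and the functor $\Eis=\mathsf p_!\mathsf q^*$ of \cite{HHS24}. The
inverse image under $\mathsf q$ of the trivial stratum is $[*/P(F_v)]$.
For a smooth representation $\Pi$ of $M(F_v)$ we therefore have
\begin{equation}\label{eq:eis-ind}
 \Eis\bigl(i_{1!}(\Pi\otimes\delta_P^{1/2})\bigr)=i_{1!}I_P(\Pi).
\end{equation}

Let $d$ be the sum of the roots in the unipotent radical of $P$. It is a
$W_v$-invariant cocharacter of $Z(M^\vee)$, and $P^\vee$ is the
parabolic subgroup that it defines. For a representation $U$ of
$(\LG)^I$, let $U_i$ be the subspace on which $d$ acts diagonally with
weight $i$. We regard $U_i$ as a representation of
$(M^\vee\rtimes W_v)^I$ through
\begin{equation}\label{eq:twist}
 (x,w)\longmapsto\bigl(x\,d(\|w\|^{1/2}),w\bigr).
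\end{equation}

\begin{proposition}\label{prop:filtration}
For a complex $\cF$ on $\Bun_M$, the object $T_U\Eis(\cF)$ has a finite
decreasing $W_v^I$-equivariant filtration with
\[
 \operatorname{gr}^i T_U\Eis(\cF)=\Eis\bigl(T^M_{U_i}\cF\bigr)[i].
\]
The filtration and these identifications are natural in $\cF$ and $U$
and compatible with fusion.
\end{proposition}

\begin{proof}
Put $\mathcal X=\Bun_P\times_{\Bun_G,h_1}\Hck^I_G$. By base change,
$T_U\Eis(\cF)$ is the direct image with proper supports of
$\mathsf q^*\cF\otimes\cS_U$ from $\mathcal X$ along $h_2$.

The fibres of $\mathcal X$ over $\Bun_P$ are Beilinson--Drinfeld
Grassmannians. Decompose them into semi-infinite orbits for $P$. This
stratifies $\mathcal X$ by the parts $\Hck_P^{I,i}$ of the Hecke stack
of $P$ on which $\cE_2$ has total $d$-degree $i$ relative to $\cE_1$.
The union of the strata of degree at least $i$ is open
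\cite[Proposition~VI.3.1]{FS}, and only finitely many strata meet the
support of $\cS_U$. Extension by zero from these open sets defines the
filtration.

On $\Hck_P^{I,i}$ the map $h_2$ factors through
\[
 r:\Hck_P^{I,i}\longrightarrow\Hck_M^{I,i}\times_{h_2,\Bun_M}\Bun_P,
\]
and $\mathsf q^*\cF$ is pulled back along $r$. After trivializing the
$P$-bundle $\cE_2$ near the legs, $r$ becomes $\Gr_P\to\Gr_M$ in degree
$-i$. Thus $r_!\cS_U$ is a constant term of a Satake sheaf. It descends
to the local Hecke stack of $M$, since the unipotent radical of $L^+P$
acts trivially on $\Gr_M$ \cite[Lemma~VI.4.1]{FS}.

Under geometric Satake, the constant term is restriction to the dual
Levi subgroup, up to a shift and a cyclotomic twist. This is compatible
with fusion \cite[Propositions~VI.7.13 and~VI.9.6, Section~IX.7]{FS}.
Exchanging the two bundles acts by the Chevalley involution, for both
$G$ and $M$ \cite[Proposition~VI.12.1]{FS}. We obtain
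$r_!\cS_U=\cS^M_{U_i}[i]$, with the twist \eqref{eq:twist}. The signs
can be read off from an irreducible representation whose highest weight
is a character of $M^\vee$. On the open stratum, $r$ is then an
isomorphism onto its image, and the kernel is the constant sheaf shifted
by $[i]$ and twisted by $(i/2)$.

The projection formula and base change now give the stated graded
pieces. They lie in the full subcategory of $W_v^I$-equivariant objects
of \cite[Section~IX.1]{FS}, and hence so do the steps of the filtration.
\end{proof}

\begin{remark}[The sign convention]\label{rem:sign}
The two possible labellings of the kernels give $\phi_\rho$ and
$\phi_{\rho^\vee}$. To see which one is ours, take $G=\mathrm{PGL}_2$
and $P=B$. By the proposition, excursion operators act on the
unnormalized induction of $\delta_B^s$ through
$\|\cdot\|^{(1/2\pm s)d}$. The inductions for $s$ and $1-s$ have the
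same constituents, which forces the minus sign.
\end{remark}

From now on, $V$ is a representation of $G^\vee$ whose highest
$d$-weight space is a line $L$. Let $\mu$ be the character of $M^\vee$
on $L$, and put $i_0=\langle\mu,d\rangle$. For a complex $\cF$ on
$\Bun_M$, put $\cF_j=(T^M_L)^j\cF[ji_0]$. The smallest step of the
filtration is a map
\[
 \beta_\cF:\Eis(\cF_1)\longrightarrow T_V\Eis(\cF).
\]

A local excursion endomorphism $a$ of $V$ induces, on the parts of
weight $i_0$, an excursion endomorphism of $L$ for the group $M$. Since
$L$ is invertible, this endomorphism is multiplication by its trace,
which is an excursion operator $\zeta_a$ for $M$.
Proposition~\ref{prop:filtration} gives
\begin{equation}\label{eq:eigen}
 a\circ\beta_\cF=\beta_\cF\circ\zeta_a .
\end{equation}
Excursion operators commute with Hecke functors. Hence the action of
$\zeta_a$ on $\cF_j$ is induced by its action on $\cF$.

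The value $a(\phi_\tau)$ commutes with $d$, so it acts on $L$ by a
scalar $c_\tau(a)$. The twist in \eqref{eq:twist} cancels the parameter
of $\delta_P^{-1/2}$. Consequently,
\begin{equation}\label{eq:scalar}
 \zeta_a\ \text{ acts on }\ \tau^\vee\otimes\delta_P^{1/2}\
 \text{ by }\ c_\tau(a).
\end{equation}

\section{Kernels on the affine Grassmannian}\label{sec:kernels}

By \eqref{eq:eigen}, the map $\beta_\cF$ behaves like an eigenvector in
$V$. We need to know that it behaves like a nonzero one. This will be
expressed by the exactness of its Koszul complex.

Let $\Pi$ be a finitely generated projective smooth
$\Lambda[M(F_v)]$-module, and put
\[
 \cF=i_{1!}(\Pi\otimes\delta_P^{1/2}),\qquad Q=I_P(\Pi).
\]
Let $\cD$ be the product over $m\geq1$ of the categories
$D(\Bun_G,\Lambda/\ell^m)$, with morphism groups tensored with $E$. Thus
a morphism vanishes in $\cD$ when a single power of $\ell$ kills all of
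its components. We regard $\Eis(\cF_j)$ as an object of $\cD$. Hecke
functors and local excursion morphisms defined over $E$ act on $\cD$,
and \eqref{eq:eigen} holds there.

Place all legs at one geometric point, with values in the completed
algebraic closure $C$ of $F_v$. This base change does not affect the
category of sheaves on $\Bun_G$ \cite[Corollary~V.2.3]{FS}. Since $F_v$
has characteristic $p$, the local ring at the leg is $C[[t]]$. The
Grassmannian and the Satake sheaves are then the analytifications of the
usual ones for the split group $G_C$. We write $\Gr$ for this usual
affine Grassmannian.

Let $\cK$ be an $L^+P$-equivariant constructible $E$-complex on $\Gr$.
Choose an integral structure, reduce it modulo each $\ell^m$, and pull
it back to $\mathcal X$. The formula
\[
 \Phi(\cK)=h_{2!}(\mathsf q^*\cF\otimes\cK)
\]
defines an exact functor to $\cD$, on which $\End(\Pi)$ acts. By base
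change,
\begin{equation}\label{eq:convolution}
 \Phi(\cK*\cS_R)=T_R\Phi(\cK)
\end{equation}
naturally in $\cK$ and in the representation $R$ of $G^\vee$.

For $j\geq0$ let $O_j=L^+P\cdot t^{j\mu}\subset\Gr$. The cocharacter
$\mu$ is dominant and central in $M$. Hence $O_j$ is an Iwahori orbit,
isomorphic to the affine space of dimension $ji_0$. Let $\Delta_j$ be
the extension by zero of $E[ji_0]$ from $O_j$. It is perverse, and so is
$\Delta_j*\cS_R$ \cite[Proposition~6]{Gai01}.

The part of the support of $\cS_V$ of degree $i_0$ is the open subset
$O_1$. The convolution map identifies the twisted product of $O_j$ and
$O_1$ with $O_{j+1}$. Extension by zero from this open subset gives
\[
 \beta_j:\Delta_{j+1}\longrightarrow\Delta_j*\cS_V .
\]
On the locus defined by $O_j$, the map $r$ of
Proposition~\ref{prop:filtration} is an isomorphism onto its image.
Therefore
\begin{equation}\label{eq:kernel}
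 \Phi(\Delta_j)=\Eis(\cF_j),\qquad \Phi(\beta_j)=\beta_{\cF_j}.
\end{equation}

Let $S=\Sym(V^*)$, with its usual grading and augmentation ideal $S_+$.
Let $\cC$ be the category of graded $G^\vee$-equivariant $S$-modules
that are finite sums of modules $S(-j)\otimes R$ with $j\geq0$. Its
objects are projective. Hence the homotopy category $K^b(\cC)$ is a full
subcategory of the derived category of graded equivariant modules. Let
$\Kos\in K^b(\cC)$ be the Koszul resolution of $S/S_+$.

The next lemma is a form of the construction in \cite[Section~3]{AB09}.

\begin{lemma}\label{lem:koszul}
There is an exact functor $\kappa$ from $K^b(\cC)$ to
$L^+P$-equivariant complexes on $\Gr$ with the following properties. It
sends $S(-j)$ to $\Delta_j$, and tensor product with $R$ to convolution
with $\cS_R$. It sends the tautological map
$S(-j-1)\to S(-j)\otimes V$ to $\beta_j$. Finally,
$\kappa(\Kos(-j))=0$ for $j\geq0$.
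\end{lemma}

\begin{proof}
All $d$-weights of $\wedge^2V$ are less than $2i_0$. The support of
$\Delta_j*\cS_{\wedge^2V}$ is therefore disjoint from $O_{j+2}$, and
there is no nonzero map to it from $\Delta_{j+2}$. Hence the iterates of
the $\beta_j$ take values in symmetric tensors and give maps
\[
 \Delta_{j+k}\longrightarrow\Delta_j*\cS_{\Sym^kV}.
\]
A morphism $S(-j-k)\otimes R\to S(-j)\otimes R'$ is a $G^\vee$-map
$\Sym^kV\otimes R\to R'$. Composing with the displayed maps defines a
functor from $\cC$ to perverse sheaves. There are no negative extensions
between perverse sheaves, so this functor extends to $K^b(\cC)$,
compatibly with convolution.

For the last assertion we use the weight functors of \cite{MV07}, taken
for a Borel subgroup of $G_C$ contained in $P$. They detect nonzero
complexes that are torus equivariant and constructible along Iwahori
orbits. Indeed, the functor of weight $\eta$ is a hyperbolic
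localization at $t^\eta$, and so it is nonzero when the orbit of
$t^\eta$ is open in the support.

The cell $O_j$ lies in a single semi-infinite orbit. The sum of the
weight functors therefore takes $\Delta_j*\cS_R$ to $R$. By the
compatibility of weight functors with convolution
\cite[Section~6]{MV07}, it takes $\beta_j*\cS_R$ to the map
$R\to V\otimes R$ given by a nonzero vector of $L$. Thus it takes
$\kappa(\Kos(-j))$ to the Koszul complex of a nonzero vector, which is
exact.
\end{proof}

For $Y\in K^b(\cC)$ and $k\geq1$, let
$\mathsf m_k:Y(-k)\otimes(V^*)^{\otimes k}\to Y$ be multiplication.

\begin{lemma}\label{lem:homological}
Let $h$ be a homological functor on $K^b(\cC)$ that vanishes on every
shift of every $\Kos(-j)\otimes R$. Suppose that $h(\mathsf m_1)=0$
whenever $Y$ is a shift of an object of $\cC$. Then $h(S)=0$.
\end{lemma}

\begin{proof}
If $Y$ has $k$ nonzero terms, then $h(\mathsf m_k)=0$ on $Y$. To see
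this, take a triangle $Y'\to Y\to Y''$ in which $Y''$ has one term and
$Y'$ has $k-1$. One multiplication moves any class into the image of the
corresponding twist of $Y'$. By induction, the remaining $k-1$
multiplications kill it.

Put $Y_0=S$. Let $Y_{i+1}$ be the cone of $\mathsf m_k$ on $Y_i$, where
$k$ is at least the number of terms of $Y_i$. Each map
$h(Y_i)\to h(Y_{i+1})$ is then injective.

On $\mathbb P(V)=\operatorname{Proj}S$, the map
$\mathcal O(-k)\otimes(V^*)^{\otimes k}\to\mathcal O$ is surjective.
Hence $Y_i$ restricts to a vector bundle placed in degree $-i$. For
$n=\dim V$, the map $S\to Y_n$ therefore restricts to a class in degree
$n$ cohomology of $\mathbb P(V)$, and this class is zero. Morphisms from
$\mathcal O$ on $\mathbb P(V)$ are the direct limit over $s$ of the
morphisms from $S_+^s$, and taking $G^\vee$-invariants is exact. Thus
the composite $S_+^s\to S\to Y_n$ is zero for large $s$. Here $S_+^s$
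stands for its minimal free resolution, which lies in $K^b(\cC)$.

The module $S/S_+^s$ is an iterated extension of the objects
$\Kos(-j)\otimes\Sym^jV^*$. So $h(S_+^s)\to h(S)$ is bijective. The
injective map $h(S)\to h(Y_n)$ is therefore zero.
\end{proof}

\section{Eigenvectors of the Galois parameter}\label{sec:eigenvectors}

Let $a_1,\dots,a_k$ be local excursion endomorphisms of $V$, defined
over $E$. Let $\zeta_i\in\End(\Pi)\otimes E$ be given by the action of
$\zeta_{a_i}$ on $\cF$. The $\zeta_i$ commute with one another and, by
naturality, with all excursion morphisms for $G$. Put
\[
 a=(a_i-\zeta_i)_i:V\longrightarrow V^{\oplus k}.
\]
Let $n=\dim V$, and let
$\omega:\triv\to V^{\otimes n}\otimes(\det V)^{-1}$ be the alternating
tensor. Define
\begin{equation}\label{eq:minors}
 g=(a^{\otimes n}\otimes1)\circ\omega:\triv\longrightarrow R,
 \qquad R=(V^{\oplus k})^{\otimes n}\otimes(\det V)^{-1}.
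\end{equation}
Thus $g$ consists of the maximal minors of $a$. It is a polynomial in
the $\zeta_i$ whose coefficients are local excursion morphisms.

We use the following results of \cite[Section~1]{DHKM24}. Parabolic
induction preserves finitely generated projective modules over
$\Lambda$, so $Q$ is such a module. Every finitely generated smooth
$\Lambda[G(F_v)]$-module is noetherian. The Bernstein centre acts on it
through a finitely generated $\Lambda$-algebra, and its invariants under
any compact open subgroup are finite over that algebra.

\begin{proposition}[The local relation]\label{prop:local}
There are an integer $s\geq1$ and an element $z$ of the Bernstein centre
of $G(F_v)$ over $\Lambda$ such that
\[
 g^{\otimes s}\circ(1-\ell z)=0
 \quad\text{as a map}\quad
 Q\otimes E\longrightarrow\mathsf T_{R^{\otimes s}}(Q)\otimes E .
\]
\end{proposition}

\begin{proof}
Since $\wedge^{n+1}V=0$, we have Cramer's identity
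\[
 \omega\otimes y=\sum_{i=1}^n\mathsf t_i(\omega\otimes y)
 \qquad(y\in V),
\]
where $\mathsf t_i$ exchanges $y$ with the $i$th factor of $\omega$.
Apply $a$ to the first $n$ factors. In every term on the right, $a$ is
applied to $y$. Thus $g\otimes\mathrm{id}_V$ factors through $a$. This
computation uses only tensor products and composition, so it is valid
for the actions on Hecke functors.

By \eqref{eq:eigen} and \eqref{eq:kernel}, we have
$a\circ\Phi(\beta_j)=0$. It follows that
\begin{equation}\label{eq:killed}
 g\circ T_{R'}\Phi(\beta_j)=0
\end{equation}
in $\cD$, for every $j\geq0$ and every representation $R'$.

Put $\Psi=\Phi\circ\kappa$, so that $\Psi(S)=i_{1!}Q$ by
\eqref{eq:eis-ind}. By \eqref{eq:convolution}, $g$ gives maps
$\Psi(Y)\to\Psi(Y\otimes R)$, natural in $Y$. Using them as transition
maps, define
\[
 h(Y)=\varinjlim_s\Hom_\cD\bigl(\Psi(S),\Psi(Y\otimes R^{\otimes s})\bigr).
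\]
This is a homological functor. It vanishes on the Koszul complexes by
Lemma~\ref{lem:koszul}. For $Y=S(-j)\otimes R'$, the map $\mathsf m_1$
is the tautological map tensored with $R'\otimes V^*$, followed by a
contraction. So \eqref{eq:killed} gives $h(\mathsf m_1)=0$, and likewise
after a shift. Lemma~\ref{lem:homological} shows that $h(S)=0$. Applied
to the identity of $\Psi(S)$, this says that $g^{\otimes s}$ vanishes on
$\Psi(S)$ for some $s$.

A nonzero multiple of $g^{\otimes s}$ is therefore an element of
\[
 \mathsf M=\Hom_{G(F_v)}\bigl(Q,\mathsf T_{R^{\otimes s}}(Q)\bigr)
\]
that is divisible by every power of $\ell$. The complex
$i_1^*T_{R^{\otimes s}}i_{1!}Q$ is compact \cite[Section~IX.3]{FS}, so
its cohomology is finitely generated. Hence $\mathsf M$ is finite over a
noetherian quotient of the Bernstein centre. By Krull's intersection
theorem, $\bigcap_m\ell^m\mathsf M$ is killed by some $1-\ell z$.
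\end{proof}

\begin{proposition}[A common eigenvector]\label{prop:eigenvector}
Suppose that $\pi_v\subset I_P(\tau)$, and let $V$ be a representation
of $G^\vee$ whose highest $d$-weight space is a line. There is a nonzero
$x\in V$ such that
\[
 a(\sigma_v)\,x=c_\tau(a)\,x
\]
for every local excursion endomorphism $a$ of $V$.
\end{proposition}

\begin{proof}
Since $V$ has finite dimension, it is enough to treat finitely many
endomorphisms $a_1,\dots,a_k$. Enlarge $E$ so that they are defined over
it. Choose $\Pi$ with a surjection $\Pi\otimes\Qlb\to\tau^\vee$.
Dualizing the embedding of $\pi_v$ gives surjections
\begin{equation}\label{eq:surjections}
 Q\otimes\Qlb\longrightarrow I_P(\tau^\vee)\longrightarrow\pi_v^\vee .
\end{equation}
By \eqref{eq:scalar}, $\zeta_i$ induces the scalar $c_\tau(a_i)$ on both
quotients.

Let $g_0\in R$ be the value of \eqref{eq:minors} at $\sigma_v$, with
$c_\tau(a_i)$ in place of $\zeta_i$. It consists of the maximal minors
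of the linear map $(a_i(\sigma_v)-c_\tau(a_i))_i$. We must show that
$g_0=0$.

Take $s$ and $z$ from Proposition~\ref{prop:local}. By
Theorem~\ref{thm:uniformization}, the operator
$g^{\otimes s}(1-\ell z)$ vanishes on the image of every $\Theta$, and
hence on $H_\triv(Q)$. Let $b:R^{\otimes s}\to\triv$ be any excursion
morphism for the global Weil group. Then
\begin{equation}\label{eq:global}
 b\circ g^{\otimes s}\circ(1-\ell z)=0
 \quad\text{on}\quad(\cA\otimes Q)_{G(F_v)} .
\end{equation}
Here $b\circ g^{\otimes s}$ is a polynomial in the $\zeta_i$ whose
coefficients are global excursion operators.

The excursion operators commute, and they act on the finite-dimensional
space $\Hom_{G(\A)}(\pi,\mathfrak H_\sigma)$. We may therefore choose
the copy of $\pi$ so that they act on it by their values at $\sigma$.
Since $Q$ is projective, $(\pi\otimes Q)_{G(F_v)}$ embeds in
$(\cA\otimes Q)_{G(F_v)}$. By \eqref{eq:surjections}, it has the nonzero
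quotient $(\pi\otimes\pi_v^\vee)_{G(F_v)}$. On this quotient,
\eqref{eq:global} reads
\[
 b(\sigma)(g_0^{\otimes s})\cdot\bigl(1-\ell z(\pi_v^\vee)\bigr)=0 .
\]
The scalar $z(\pi_v^\vee)$ is an eigenvalue of an integral Hecke
operator on a compactly supported function. It is thus an $\ell$-adic
integer, and the second factor is nonzero.

The vector $g_0^{\otimes s}$ is fixed by the reductive group
$Z_{G^\vee}(\sigma)$. By Lemma~\ref{lem:values}(1), $b(\sigma)$ runs
through all linear forms fixed by that group. Hence
$g_0^{\otimes s}=0$, and so $g_0=0$.
\end{proof}

\section{The main theorem and its consequences}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:ss} we may assume that $\phi=\phi_\tau$. Choose an
irreducible representation $V_0$ of $G^\vee$ whose highest weight line
$L_0$ has stabilizer $P^\vee$. Then $L_0$ is its highest $d$-weight
space. Since $d$ is a cocharacter of $Z_\phi$, the subgroup
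$Z_\phi\cap P^\vee$ is parabolic in $Z_\phi$. The orbit
$X=Z_\phi\cdot L_0$ is therefore closed in $\mathbb P(V_0)$. We claim
that $N$ kills some line in $X$.

Fix $k\geq1$ and put $V=V_0^{\otimes k}$. Let $V_X$ be the span of the
tensors $y^{\otimes k}$ with $[y]\in X$, and choose a
$Z_\phi$-equivariant projection $f$ of $V$ onto $V_X$.
Lemma~\ref{lem:values} gives local excursion endomorphisms with
\[
 a_1(\sigma_v)=a_1(\phi)=f,\qquad
 a_2(\sigma_v)=N\otimes1\otimes\dots\otimes1,\qquad a_2(\phi)=0 .
\]
Thus $c_\tau(a_1)=1$ and $c_\tau(a_2)=0$.
Proposition~\ref{prop:eigenvector} provides a nonzero $x\in V_X$ that is
killed by $N\otimes1\otimes\dots\otimes1$.

Let $\mathfrak a\subset\Sym(V_0^*)$ be the ideal generated by the
equations of $X$ and by the linear forms $\eta\circ N$ with
$\eta\in V_0^*$. The symmetric tensor $x$ is a nonzero linear form on
$\Sym^k(V_0^*)$ that vanishes on the degree $k$ part of $\mathfrak a$.
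Such a form exists for every $k$. By the projective Nullstellensatz,
\[
 X_N=\{[y]\in X:Ny=0\}
\]
is nonempty, as claimed.

The unipotent element $u$ of \eqref{eq:WD} lies in $Z_\phi$ and commutes
with $N$. It acts on the projective variety $X_N$, and so it has a fixed
point there. Conjugating by $Z_\phi$, we may take this point to be
$L_0$. Then $u\in P^\vee$ and $N\in\fp^\vee$, while $\phi=\phi_\tau$
takes values in ${}^LM$. Now \eqref{eq:WD} gives \eqref{eq:main}.
\end{proof}

The corollaries use Deligne's theorem on the weights of local monodromy,
in the following form.

\begin{lemma}[Deligne]\label{lem:weights}
The elements $N$ and $2(\lambda-\nu)$ are the raising and neutral
elements of an $\mathfrak{sl}_2$-triple in $\fg^\vee$, possibly zero.
Both commute with $\nu$.
\end{lemma}

\begin{proof}
The cocharacter $\nu$ centralizes $\sigma_v$, and hence $\lambda$ and
$N$. Apply \cite[Th\'eor\`eme~1.8.4]{Del80} to each pure summand of a
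faithful representation. It says that the eigenvalues of
$2(\lambda-\nu)$ are integers, and that $N^i$ maps the eigenspace for
$-i$ isomorphically onto the eigenspace for $i$. This gives a triple in
the general linear Lie algebra. Projecting its third element
$G^\vee$-equivariantly to $\fg^\vee$ gives the required triple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramanujan}]
Apply Theorem~\ref{thm:main} to the Langlands datum $(P,\tau)$ of
$\pi_v$. Let $\eta$ be a dominant weight of $G^\vee$ that is a character
of $M^\vee$, and consider the irreducible representation of highest
weight $\eta$. Its highest weight vector is killed by $N$, because $N$
is a nilpotent element of $\fp^\vee$. The parameter $\phi_\tau$ is
compatible with central characters, so $\lambda$ acts on this vector by
$\langle\eta,e(\tau)\rangle$.

By Lemma~\ref{lem:weights}, the eigenvalues of $\lambda-\nu$ on $\ker N$
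are nonnegative. The smallest eigenvalue of $\nu$ in this representation
is $\langle\eta,w_0\nu(\sigma)\rangle$, where $w_0$ is the longest Weyl
element. Hence
\[
 \langle\eta,\ e(\tau)-w_0\nu(\sigma)\rangle\geq0 .
\]
Taking for $\eta$ the characters of $G^\vee$ shows that
$e(\tau)-w_0\nu(\sigma)=\sum c_\alpha\alpha$, where $\alpha$ runs over
the simple coroots of $G^\vee$. Taking multiples of fundamental weights
shows that $c_\alpha\geq0$ when $\alpha$ is not a coroot of $M^\vee$.

The sum of the remaining terms equals
\[
 e(\tau)-w_0\nu(\sigma)-\sum_{\alpha\notin M^\vee}c_\alpha\alpha .
\]
It is dominant for $M^\vee$, so its coefficients are nonnegative as
well. Applying $w_0$ gives $\nu(\pi_v)=w_0e(\tau)\leq\nu(\sigma)$.

Suppose that $v$ is unramified. Then $\pi_v\subset I_B(\chi)$ for an
unramified character $\chi$ whose real part $\lambda$ is antidominant
and conjugate to $\nu(\pi_v)$. The eigenvalues of $\lambda$ on
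$\fb^\vee$ are nonpositive, whereas $[\lambda,N]=N$.
Theorem~\ref{thm:main} gives $N=0$, and Lemma~\ref{lem:weights} gives
$\lambda=\nu$. This proves the equality.

If $\pi$ is tempered at an unramified place, then $\nu(\sigma)=0$. Each
$\nu(\pi_v)$ is then dominant and at most zero, so it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monodromy}]
Let $(\phi_\tau,N_\tau)$ be a Langlands lift, and put $\phi=\phi_\tau$.
The triple of Definition~\ref{def:lift} preserves $\fp^\vee$. On
$\cV_\phi\cap\fp^\vee$, the element $\lambda$ acts by $1$ and $e(\tau)$
has nonpositive eigenvalues. The neutral element therefore has
eigenvalues at least $2$ there, and this space lies in
$[\fp^\vee,N_\tau]$. Decomposing under the semisimple action of $\phi$
gives
\[
 [\operatorname{Lie}(Z_\phi\cap P^\vee),N_\tau]=\cV_\phi\cap\fp^\vee .
\]
So the orbit of $N_\tau$ under $Z_\phi\cap P^\vee$ is open and dense in
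$\cV_\phi\cap\fp^\vee$. This proves uniqueness. By
Theorem~\ref{thm:main}, a $Z_\phi$-conjugate of $N$ lies in
$\cV_\phi\cap\fp^\vee$, which proves the closure relation.

If $\pi$ is tempered at an unramified place, then $\nu=0$, $P=G$, and
$e(\tau)=0$ by Corollary~\ref{cor:ramanujan}. Lemma~\ref{lem:weights}
then says that $(\phi,N)$ is itself a Langlands lift.
\end{proof}

We return to the condition of Bella\"iche and Chenevier, in the form
given in \cite[Section~7]{LYZZ}. Over function fields it has the
expected effect on the Galois parameter, and its regularity hypothesis
can be dropped.

\begin{corollary}[Vanishing of Galois monodromy]\label{cor:vanishing}
Suppose that $\pi_v\subset I_P(\tau)$ and that
$\cV_{\phi_\tau}\cap\fp^\vee=0$. Then $\sigma(I_v)$ is finite.

This applies in the following case. The group $G_{F_v}$ is quasi-split
and splits over a finite Galois extension $F'$ of $F_v$. The subgroup
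$P$ is a Borel subgroup, $\tau=\chi$ is a character, and
\[
 \chi\circ\mathrm{Nm}_{F'/F_v}\circ\alpha^\vee\ne|\cdot|_{F'}
 \qquad\text{for every positive absolute coroot }\alpha^\vee .
\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} gives $N=0$. In the stated case, $W_{F'}$ acts on
the root spaces of $\fb^\vee$ through the displayed characters, and
trivially on the Cartan subalgebra. So the character $\|\cdot\|$ does
not occur in $\fb^\vee$.
\end{proof}

\begin{remark}
For regular $\chi$, the monodromy of the socle computed in \cite{LYZZ}
is a generic element of $\cV_{\phi_\chi}\cap\fb^\vee$, written as a sum
of root vectors. Theorem~\ref{thm:main} says that the Galois monodromy
is supported on the same roots. By Corollary~\ref{cor:monodromy}, all of
them occur when $\pi$ is tempered.
\end{remark}

\begin{remark}
Both inequalities can be strict. Let $G$ be semisimple and anisotropic
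over $F_v$, and let $\pi$ be the trivial representation, which is then
cuspidal. In this case $\pi_v$ is tempered and its Langlands lift has
regular monodromy, whereas $\nu(\sigma)$ is regular and $N=0$.
\end{remark}

\begin{remark}
Our results do not determine $\nu(\sigma)$. They carry any unramified
case of the Ramanujan conjecture over to all places. For example,
\cite{OAIa} treats split adjoint absolutely simple groups. It asserts
that a cuspidal representation with one generic unramified component is
tempered at all unramified places. Combined with
Corollary~\ref{cor:ramanujan}, this gives temperedness everywhere, in
all types and without global genericity. No proof in this paper uses
\cite{OAIa} or \cite{OAIb}.
\end{remark}

\subsection{The case of \texorpdfstring{$\mathrm{GL}_2$}{GL2}}
For $\pi_v\subset I_B(\chi_1,\chi_2)$, the theorem says that $\sigma_v$
has a subrepresentation corresponding to $\chi_1$, with quotient
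corresponding to $\chi_2$. The Steinberg representation is the socle of
$I_B(|\cdot|^{1/2},|\cdot|^{-1/2})$. Its parameter has
\[
 \phi(\Fr)=\begin{pmatrix}q_v^{-1/2}&0\\0&q_v^{1/2}\end{pmatrix},
 \qquad N=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
The only stable line is $\ker N$, on which $W_v$ acts by
$\|\cdot\|^{1/2}$. Thus \eqref{eq:main} agrees with the known
local--global compatibility for $\mathrm{GL}_2$. It would be false for
the opposite parabolic subgroup.

\section{An example for split \texorpdfstring{$G_2$}{G2}}\label{sec:G2}

Let $G$ be split of type $G_2$. Write $\alpha$ and $\beta$ for the short
and long simple roots of $G^\vee$. Take $\phi=\|\cdot\|^\lambda$, where
$\alpha(\lambda)=0$ and $\beta(\lambda)=1$. The corresponding unramified
character is not regular, and it has six Weyl conjugates.

The group $Z_\phi$ is $\mathrm{GL}_2$. The space $\cV_\phi$ is the sum
of the root spaces for
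\[
 \beta,\qquad\beta+\alpha,\qquad\beta+2\alpha,\qquad\beta+3\alpha,
\]
and we identify it with the space of binary cubic forms. Its open orbit
consists of the forms with distinct roots. By Lemma~\ref{lem:weights},
$N$ lies in this orbit if $\nu(\sigma)=0$.

The six conjugates $\chi$ correspond to the six positive systems that
contain $\alpha$. Let $k(\chi)$ be the number of displayed roots in the
positive system of $\chi$. Its six values are $4,3,2,2,1,0$. The
subspace $\cV_\phi\cap\fb^\vee$ consists of the cubics divisible by the
$(4-k(\chi))$th power of a fixed linear form. If
$\pi_v\subset I_B(\chi)$, Theorem~\ref{thm:main} therefore gives the
following restrictions:
\[
\begin{array}{c|l}
 k(\chi)&\text{Galois monodromy }N\\ \hline
 4,\ 3&\text{no condition}\\
 2&\text{divisible by the square of a linear form}\\
 1&\text{divisible by the cube of a linear form}\\
 0&\text{zero}
\end{array}
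\]
In the last three rows, $N$ lies outside the open orbit. A cuspidal
representation with one such local component is therefore nontempered at
every unramified place.

\begin{thebibliography}{DHKM24}

\bibitem[AB09]{AB09} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse
sheaves on affine flags and Langlands dual group}, Israel J. Math.
\textbf{170} (2009), 135--183.

\bibitem[BC09]{BC09} J.~Bella\"iche and G.~Chenevier, \emph{Families of
Galois representations and Selmer groups}, Ast\'erisque \textbf{324}
(2009).

\bibitem[BG02]{BG02} A.~Braverman and D.~Gaitsgory, \emph{Geometric
Eisenstein series}, Invent. Math. \textbf{150} (2002), 287--384.

\bibitem[CH23]{CH23} D.~Ciubotaru and M.~Harris, \emph{On the
generalized Ramanujan conjecture over function fields}, preprint, 2023.

\bibitem[DHKM24]{DHKM24} J.-F.~Dat, D.~Helm, R.~Kurinczuk, and G.~Moss,
\emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math.
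Soc. \textbf{37} (2024), 929--949.

\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil. II},
Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of
the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Gai01]{Gai01} D.~Gaitsgory, \emph{Construction of central
elements in the affine Hecke algebra via nearby cycles}, Invent. Math.
\textbf{144} (2001), 253--280.

\bibitem[GHS24]{GHS24} W.~T.~Gan, M.~Harris, and W.~Sawin, \emph{Local
parameters of supercuspidal representations}, with an appendix by
R.~Beuzart-Plessis, Forum Math. Pi \textbf{12} (2024).

\bibitem[GL17]{GL17} A.~Genestier and V.~Lafforgue, \emph{Chtoucas
restreints pour les groupes r\'eductifs et param\'etrisation de
Langlands locale}, arXiv:1709.00978.

\bibitem[Ham22]{Ham22} L.~Hamann, \emph{Geometric Eisenstein series,
intertwining operators, and Shahidi's averaging formula},
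arXiv:2209.08175.

\bibitem[HHS24]{HHS24} L.~Hamann, D.~Hansen, and P.~Scholze,
\emph{Geometric Eisenstein series I: finiteness theorems},
arXiv:2409.07363.

\bibitem[Hel23]{Hel23} E.~Hellmann, \emph{On the derived category of the
Iwahori--Hecke algebra}, Compos. Math. \textbf{159} (2023).

\bibitem[Laf02]{LLaf02} L.~Lafforgue, \emph{Chtoucas de Drinfeld et
correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[Laf18]{Laf18} V.~Lafforgue, \emph{Chtoucas pour les groupes
r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math.
Soc. \textbf{31} (2018), 719--891.

\bibitem[LZ18]{LZ18} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition
au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.

\bibitem[LYZZ26]{LYZZ} H.~Li, X.~Yang, J.~Zhang, and Y.~Zhao,
\emph{Enhanced Langlands parameters of regular principal series},
arXiv:2610.29471.

\bibitem[LH23]{LH23} S.~D.~Li-Huerta, \emph{Local-global compatibility
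over function fields}, arXiv:2301.09711.

\bibitem[Lom09]{Lom09} L.~A.~Lomel\'i, \emph{Functoriality for the
classical groups over function fields}, Int. Math. Res. Not. (2009),
4271--4335.

\bibitem[MV07]{MV07} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric
Langlands duality and representations of algebraic groups over
commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[OAI26a]{OAIa} OpenAI, \emph{Ramanujan--Arthur decompositions of
cuspidal functions at full finite level}, preprint, September 2026,
github.com/openai/math.

\bibitem[OAI26b]{OAIb} OpenAI, \emph{Temperedness at ramified places for
globally generic exceptional groups}, preprint, October 2026,
github.com/openai/math.

\bibitem[Ric88]{Ric88} R.~W.~Richardson, \emph{Conjugacy classes of
$n$-tuples in Lie algebras and algebraic groups}, Duke Math. J.
\textbf{57} (1988), 1--35.

\bibitem[Sal23]{Sal23} A.~Salmon, \emph{Unipotent nearby cycles and the
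cohomology of shtukas}, Compos. Math. \textbf{159} (2023).

\bibitem[ST21]{ST21} W.~Sawin and N.~Templier, \emph{On the Ramanujan
conjecture for automorphic forms over function fields I. Geometry},
J. Amer. Math. Soc. \textbf{34} (2021), 653--746.

\bibitem[Sol23]{Sol23} M.~Solleveld, \emph{On principal series
representations of quasi-split reductive $p$-adic groups},
arXiv:2304.06418.

\bibitem[Xue20]{Xue20} C.~Xue, \emph{Smoothness of cohomology sheaves of
stacks of shtukas}, arXiv:2012.12833.

\bibitem[Zhu20]{Zhu20} X.~Zhu, \emph{Coherent sheaves on the stack of
Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
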